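\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\la{\lambda}
\def\G{\Gamma}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Pb{\mathbb P}
\def\En{\mathsf E}
\def\HH{\mathbf H}
\def\II{\mathbf I}
\def\lv{\mathbf l}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cS{\mathcal S}

\title{A Sharp Bound for Products and Quotients of Difference Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\subset\C$ be a finite set with at least two elements and let $D=A-A$. We show that $|DD|,\,|D/D|\gg|D|^{3/2}$. This is best possible up to the absolute constant, and it replaces the exponents $13/12$ and $9/8$ obtained by Shkredov for real sets.
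\end{abstract}

\section{Introduction}

For finite sets $A,B\subset\C$ we write $A+B$, $A-B$, $AB$ and $A/B$ for the sets of all sums, differences, products and quotients of an element of $A$ and an element of $B$, division by zero being excluded. Erd\H{o}s and Szemer\'edi \cite{ES} discovered that $A+A$ and $AA$ cannot both be small. Their conjectured exponent is now known to be wrong for real sets \cite{BSSZ}, and it is natural to ask in which sum--product questions progressions remain the extremal examples. We answer one such question.

\medskip
{\bf Problem.} {\it Let $D=A-A$. How small can $DD$ and $D/D$ be in terms of $|D|$?}
\medskip

Roche-Newton and Zhelezov \cite{RNZ} used the Subspace Theorem to gain a subpolynomial factor over the trivial bound. The first power saving is due to Shkredov \cite{Sh}, who used the Szemer\'edi--Trotter Theorem.

\begin{theorem}[Shkredov]\label{t:Sh}
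Let $A\subset\R$ be finite, $|A|\ge2$, and $D=A-A$. Then
$$|DD|\gg|D|^{1+\frac1{12}}\log^{-\frac14}|D|\,,\qquad |D/D|\gg|D|^{1+\frac18}\log^{-\frac58}|D|\,.$$
\end{theorem}

We have not found better exponents in the literature; for other fields see \cite{MPRRS}. In the opposite direction, it is shown in \cite{Sh} that $A=\{2,4,\dots,2^n\}$ has $|DD|,|D/D|\le25|D|^{3/2}$. Our main result says that this example is extremal up to a constant factor.

\begin{theorem}\label{t:main}
Let $A\subset\C$ be finite, $|A|\ge2$, and $D=A-A$. Then
$$|DD|,\ |D/D|\gg|D|^{3/2}\,.$$
\end{theorem}

The constant is absolute, but the proof is by compactness and gives no value for it. On the way we obtain an estimate which is stronger when $D$ is small.

\begin{theorem}\label{t:AD}
Under the same assumptions, $|DD|,\,|D/D|\gg_\eps|D||A|^{1-\eps}$ for every $\eps>0$.
\end{theorem}

\begin{corollary}
If $|DD|\ll|A|^2$ or $|D/D|\ll|A|^2$, then $|A-A|\ll_\eps|A|^{1+\eps}$.
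\end{corollary}

Up to the factor $|A|^\eps$ this was conjectured in \cite{RNZ}; the exponents in \cite{Sh} are $9/5$ and $5/3$. For $A=\{1,\dots,n\}$ one has $|DD|=o(|D||A|)$. So the $\eps$ in Theorem \ref{t:AD} cannot be dropped, and Theorem \ref{t:main} requires a study of the nearly extremal sets.

The proof has three parts. In section \ref{sec:sumsets} we show that, modulo a subgroup $V$ of rank $|A|^{o(1)}$, a typical product determines its factors up to very few possibilities. In section \ref{sec:heights} we show that a typical difference $x-y$ is congruent modulo $V$ to only $|A|^{o(1)}$ differences $x'-y$. These two facts give Theorem \ref{t:AD}. In section \ref{sec:proof} we suppose that Theorem \ref{t:main} fails. Using the results of section \ref{sec:subspace}, we then find that the ratios $(x'-y)/(x-y)$ which cause coincidences of products fill out a large approximate multiplicative group. Such ratios must be widely spread, in size or in argument, at some place of a number field. This is incompatible with elementary facts about triangles, for instance that the cosines of the angles add up to at least one.

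Section \ref{sec:heights} owes its framework to OpenAI's proof of the weak pinned distance theorem \cite{OAI}. From there we take the extremal sequence and its subset estimate, the reading of the product formula as an identity for overlaps of nested cells, the resulting variance estimate, and the separate treatment of bounded heights. The rank enters through Auerbach's lemma, as in the work of Lu \cite{Lu} on dot products, which builds on the machine-found solution of a problem of Erd\H{o}s and Tur\'an. Other borrowed ideas are credited where they are used.

Logarithms are natural, and the rank of an abelian group $\G$ is $\dim(\G\otimes\Q)$. Statements containing $o(\cdot)$ concern sequences of configurations with $n\to\infty$. The index is suppressed, and we pass to subsequences freely. Since such statements hold for every sequence, their error terms are uniform. Constants in $\ll$ and $O(\cdot)$ never depend on the index, and in particular not on the number field.

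\section{Preliminaries}

We use the Pl\"unnecke--Ruzsa inequality, Ruzsa's covering lemma and the Balog--Szemer\'edi--Gowers Theorem as given in \cite{TV}. Write $\En(X,Y)$ for the number of solutions of $x+y=x'+y'$ with $x,x'\in X$ and $y,y'\in Y$. The asymmetric Balog--Szemer\'edi--Gowers Theorem \cite[Theorem 2.35]{TV}, with its parameter $\eps$ tending to zero slowly, gives the following.

\begin{theorem}\label{t:BSG}
Let $X,Y$ be finite nonempty subsets of an abelian group with $|X|\le n^2$ and $\En(X,Y)\ge n^{-o(1)}|X||Y|^2$. Then there is an $n^{o(1)}$-approximate group $P$ such that some translate of $P$ contains $n^{-o(1)}|Y|$ elements of $Y$, and some translate contains $n^{-o(1)}|P|$ elements of $X$.
\end{theorem}

We need four more results.

\begin{theorem}[{\cite[Theorem 1.3]{GGMT}}]\label{t:PFR}
If $P\subset\Z^d$ is finite and $|P+P|\le K|P|$, $K\ge2$, then $P$ has a subset of size at least $K^{-O(1)}|P|$ and affine dimension $O(\log K)$.
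\end{theorem}

\begin{theorem}[\cite{ESS}]\label{t:ESS}
Let $\G\le\C^*$ have rank $r$ and let $a_1,\dots,a_j\in\C^*$. The equation $a_1g_1+\dots+a_jg_j=1$ has at most $\exp(O_j(r+1))$ solutions in $\G^j$ without vanishing subsums.
\end{theorem}

\begin{theorem}[\cite{BSS}]\label{t:BSS}
For any $r$-dimensional space of real functions $\xi$ on a finite probability space there are weights $s_v\ge0$, at most $4r$ of them nonzero, such that $\E\xi^2\le\sum_vs_v\xi(v)^2\le9\E\xi^2$ for all $\xi$ in the space.
\end{theorem}

Let $h$ be the absolute logarithmic Weil height, with $h(\infty)=0$. Its basic properties, including Northcott's theorem, can be found in \cite{BG}.

\begin{theorem}[\cite{Bilu}]\label{t:Bilu}
If the heights of a sequence of algebraic numbers tend to zero and their degrees tend to infinity, then their conjugates become equidistributed on the unit circle.
\end{theorem}

Below $k$ is a number field. For each place $v$ let $|\cdot|_v$ extend the standard absolute value of $\Q_v$, and put $d_v=[k_v:\Q_v]/[k:\Q]$. Then $\sum_{v\mid\infty}d_v=1$, and $\sum_vd_v\log|t|_v=0$ for $t\in k^*$. Put
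$$\lv(t)=(\log|t|_v)_v\,,\qquad\|\xi\|=\sum_vd_v|\xi_v|\,,$$
so that $\|\lv(t)\|=2h(t)$. Let $V\le k^*$ have rank at most $r$. By Auerbach's lemma the span of $\lv(V)$ has a basis of unit vectors $e_i$ whose coordinate functionals have norm one. Hence the vector $E=\sum_i|e_i|$ satisfies
\begin{equation}\label{f:env}
\|E\|\le r\,,\qquad\big|\log|t|_v\big|\le\|\lv(t)\|\,E_v\quad\text{for all }t\in V\text{ and all }v\,.
\end{equation}

We write $\HH$ and $\II$ for Shannon entropy and mutual information. For independent random elements of an abelian group we have Ruzsa's inequality (see \cite{Tao})
\begin{equation}\label{f:Ruzsa}
\HH(a-c)\le\HH(a-b)+\HH(b-c)-\HH(b)\,.
\end{equation}
If an event has probability $p$ under the law of $(a,b)$ and at most $q$ under the product of the marginals, then the data processing inequality gives
\begin{equation}\label{f:Fano}
p\log(1/q)\le\II(a;b)+\log2\,.
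\end{equation}

\section{Some consequences of the Subspace Theorem}\label{sec:subspace}

Part (a) of the next lemma is \cite[Lemma 2.1]{RNZ}. The other parts are proved by the same counting of paths, which goes back to \cite{SSZ}. For results related to (b) over $\Q$ see \cite{HRZ}.

\begin{lemma}\label{l:paths}
Let $\G\le\C^*$ have rank $o(\log n)$, let $A\subset\C$, $|A|=n$, and put $D_*=(A-A)\setminus\{0\}$.

(a) Each coset of $\G$ contains at most $n^{1+o(1)}$ elements of $D_*$.

(b) If $p\ne0$ and $\Delta$ is a union of $t$ cosets of $\G$, then at most $tn^{o(1)}$ elements $d\in D_*$ satisfy $d,\,d-p\in\Delta$.

(c) At most $n^{2+o(1)}$ pairs $(d,d')\in D_*^2$ satisfy $1-d'/d\in\G$.
\end{lemma}

\begin{proof}
In (b) and (c) we form a bipartite multigraph and show that every subgraph has minimum degree $\delta\le n^{o(1)}$, which suffices. For each fixed $\ell$ we count walks with a given start, forbidding $O_\ell(1)$ choices at every step, and show that only $n^{o(1)}$ of them have a given end. Then $\delta\le O_\ell(1)+n^{2/\ell+o(1)}$, as required.

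(b) Dilate so that $p=1$. Regard each element $x$ under consideration as an edge from the left vertex $x\G$ to the right vertex $(x-1)\G$. Consider sequences of edges $x_0,\dots,x_\ell$ in which consecutive edges share alternately their left and their right vertex. Let $\epsilon_i\in\{0,1\}$ be the parity of $i$, and define $g_i\in\G$ by $g_0=1$ and $g_{i+1}(x_{i+1}-\epsilon_i)=g_i(x_i-\epsilon_i)$. Then
$$g_\ell(x_\ell-\epsilon_{\ell-1})=x_0-g_1+g_2-\dots\pm g_{\ell-1}\,.$$
We forbid the choices which create a vanishing subsum on the right. Given $x_0$ and $x_\ell$, Theorem \ref{t:ESS} leaves $n^{o(1)}$ possibilities for the $g_i$, and these determine the walk.

(c) The pairs are the edges of a graph on two copies of $D_*$. A walk of length $2\ell$ from $d$ to $sd$ is determined by a solution of
\begin{equation}\label{f:prod}
\prod_{i\le\ell}(1-\la_i)=s\prod_{j\le\ell}(1-\la'_j)\,,\qquad\la_i,\la_j'\in\G\setminus\{1\}\,.
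\end{equation}
We forbid all relations $\la_i^b=(\la_j')^a$ with $1\le|a|,|b|\le C_\ell$, where $C_\ell$ is large. Expand \eqref{f:prod} and partition its terms into minimal vanishing subsums. There are $O_\ell(1)$ partitions, and for each of them Theorem \ref{t:ESS} leaves $n^{o(1)}$ possibilities for the ratios of the monomials within the blocks. If the exponent vectors of these ratios span $\Q^{2\ell}$, then the ratios determine the solution up to $O_\ell(1)$ choices.

Otherwise a nonzero integer vector $(a_i,b_j)$, with entries bounded by $C_\ell$, is orthogonal to all these exponent vectors. Then \eqref{f:prod} remains true for $\la_it^{a_i}$ and $\la'_jt^{b_j}$, for every $t\in\C^*$. Suppose, say, that $a_i\ne0$, and choose $t$ with $\la_it^{a_i}=1$. Then $\la'_jt^{b_j}=1$ for some $j$. So $b_j\ne0$ and $\la_i^{b_j}=(\la'_j)^{a_i}$, which is forbidden.
\end{proof}

As in \cite{Mud}, we now combine Theorems \ref{t:PFR} and \ref{t:ESS}. Put
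$$\cS_\eta=\{s\in\C^*:\ |D_*\cap sD_*|\ge\eta|D_*|\}\,.$$
This set is closed under inversion and does not change if $D_*$ is replaced by $D_*^{-1}$.

\begin{corollary}\label{c:sym}
If $\eta=n^{-o(1)}$, then $|\cS_\eta|\le n^{1+o(1)}$, and $\cS_\eta$ is covered by $n^{o(1)}$ groups of rank $o(\log n)$.
\end{corollary}

\begin{proof}
Let $Y\subseteq\cS_\eta$ be nonempty. By the Cauchy--Schwarz inequality the multiplicative energy of $D_*$ and $Y$ is at least $\eta^2|D_*||Y|^2$. Take $P$ from Theorem \ref{t:BSG}. Applying Theorem \ref{t:PFR} and the covering lemma to the image of $P$ modulo torsion, we cover $P$ by $n^{o(1)}$ cosets of a group of rank $o(\log n)$. Lemma \ref{l:paths}(a) now gives $|P|\le n^{1+o(1)}$, whence $|Y|\le n^{1+o(1)}$. Moreover, a proportion $n^{-o(1)}$ of $Y$ lies in one group of rank $o(\log n)$. Removing such parts repeatedly gives the covering.
\end{proof}

\section{Sumsets modulo a subgroup of small rank}\label{sec:sumsets}

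In this section the group is written additively.

\begin{theorem}\label{t:list}
Let $C\ge1$ and $0<\beta<1$. There is $M=M(C,\beta)$ such that the following holds for all sufficiently large integers $m$. Let $Z$ be a nonempty subset of an abelian group, $|Z|\le m^C$. Then there is a subgroup $V$ of rank at most $m^2$ with this property. For every multiset $U$ with $|U|\le m^C$ one can assign to each $w\in Z+U$ a list $\cL(w)$ of at most $M$ cosets of $V$, so that $u+V\in\cL(z+u)$ for all but $\beta|Z||U|$ pairs $(z,u)\in Z\times U$.
\end{theorem}

The proof uses Forster's radial isotropic position \cite{For}, which was applied to short linear relations in \cite{DSW}. It also uses the method of \cite{ABS} for passing from many large eigenvalues to a small set that does not expand.

\begin{proof}
Let $z$ be uniform on $Z$. Start with $V=0$, and replace $V$ by $V+V'$ whenever a subgroup $V'$ of rank at most $m$ satisfies $\HH(z+V\mid z+V+V')>m^{-1/2}$. Each step lowers $\HH(z+V)$ by this amount, so there are at most $Cm^{1/2}\log m\le m$ steps. For the final $V$ and any $V'$ of rank at most $m$,
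\begin{equation}\label{f:sat}
\text{after deleting at most $m^{-1/2}|Z|$ elements of $Z$, }\ z-z'\in V'\ \text{ implies }\ z-z'\in V\,.
\end{equation}
Indeed, keep the most popular coset of $V$ in each coset of $V+V'$, and note that a distribution with largest atom $p$ has entropy at least $1-p$.

A \emph{bunch} is a set of pairs $(z,u)\in Z\times U$ with the same sum and with pairwise incongruent $u$ modulo $V$. Call a nonempty multiset $U$ \emph{$(\beta,M)$-bad} if some disjoint bunches of size at least $M$ cover at least $\beta|Z||U|$ pairs. If $U$ is not bad, take a maximal disjoint family of such bunches. The uncovered pairs with a given sum involve fewer than $M$ cosets, and these form the required list.

We shall find $\beta',c>0$, depending only on $C$ and $\beta$, such that for large $M$ and $m$ every $(\beta,M)$-bad $U$ with $|U|\le m^C$ contains a $(\beta',cM)$-bad $U'$ with $|U'|\le m^{-1/4}|U|$. Applying this $\lfloor4C\rfloor+1$ times shows that no $U$ is bad if $M$ is large enough.

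\smallskip
{\it Step 1: a Euclidean structure.} Remove linearly independent $m$-tuples from $U$ for as long as possible. Let $U_1$ be their union and $U_0$ the rest, which generates a group of rank less than $m$. By \eqref{f:sat}, disjoint bunches of size at least two in $Z\times U_0$ cover at most $2m^{-1/2}|Z||U|$ pairs. In particular $U_1$ is nonempty.

Map the group generated by $U_1$ to $\R^m$ by a generic homomorphism, so that each tuple becomes a basis. By Hadamard's inequality the function $\E_{u\in U_1}\log|gu|-\frac1m\log|\det g|$ is bounded below on $GL_m(\R)$. Compose the homomorphism with a matrix $g$ at which this function is within $1/(10m)$ of its infimum. We keep the same letters for the images and write $\hat u=u/|u|$. Comparing $g$ with $g$ followed by a contraction by the factor $\sqrt2$ along a unit vector $e$, we get
\begin{equation}\label{f:iso}
\E_{u\in U_1}\langle\hat u,e\rangle^2\le2/m\,.
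\end{equation}

Put $\ell=\lceil24C/\beta\rceil$. Order $U_1$ by decreasing length and split it into consecutive parts $U^{(1)},\dots,U^{(\ell)}$ whose sizes differ by at most one. Cut each given bunch along $U_0,U^{(1)},\dots,U^{(\ell)}$. Discard the pieces of size less than $\beta M/(4\ell+4)$, and then the pieces over $U_0$. We call the remaining pieces \emph{cells}. They cover at least $\beta|Z||U|/2$ pairs. From now on $U$ means $U_1$.

\smallskip
{\it Step 2: the vectors in a cell are correlated.} Let $z_0$ be uniform on $Z$. For $t=1,\dots,\ell$ choose $u_t\in U^{(t)}$ uniformly and independently of the past. Let $(z_t,u'_t)$ be a uniform element of the cell containing $(z_{t-1},u_t)$, or this pair itself if it lies in no cell. The $z_t$ are uniform on $Z$ and form a Markov chain. Put
$$w_t=z_\ell-z_{t-1}=\sum_{i\ge t}(u_i-u_i')\,,\qquad p_t=u_t-w_t=u'_t-(z_\ell-z_t)\,.$$
We have $\II(u_t;w_t)\le\II(u_t;z_\ell\mid z_{t-1})\le\HH(z_\ell\mid z_{t-1})-\HH(z_\ell\mid z_t)$, so $\sum_t\II(u_t;w_t)\le C\log m$.

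Consider the event that $(z_{t-1},u_t)$ lies in a cell and $|u'_t|\le|u_t|$. The probabilities of these events add up to at least $\beta\ell/6$. On such an event $|w_t|,|p_t|\le2\ell|u_t|$. Since $u_t=w_t+p_t$, it follows that
$$\langle\hat u_t,\hat w_t\rangle\ge1/(4\ell)\qquad\text{or}\qquad\langle\hat u_t,\hat p_t\rangle\ge1/(4\ell)\,,$$
where $\hat0=0$. By \eqref{f:iso} the first inequality would have probability $O(\ell^3/m)$ if $u_t$ and $w_t$ were independent. So by \eqref{f:Fano} its actual probabilities add up to at most $2C\le\beta\ell/12$. The second inequality therefore accounts for at least $\beta\ell/12$.

Given the cell $F$ used at time $t$, the element $u_t$ is uniform in $F$ and independent of $p_t$. Hence the conditional mean of $\langle\hat u_t,\hat p_t\rangle^2$ is at most the Hilbert--Schmidt norm of $\Sigma_F=\E_{u\in F}\,\hat u\otimes\hat u$. By the Cauchy--Schwarz inequality there is $\kappa=\kappa(C,\beta)\in(0,1/2)$ with
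\begin{equation}\label{f:corr}
\sum_F|F|\,\|\Sigma_F\|_{HS}^2\ge\kappa|Z||U|\,.
\end{equation}

{\it Step 3: passing to a small subset.} Define matrices on $U\times U$ by
$$P(u,u')=\frac1{|Z|}\sum_{F\ni u,u'}\frac1{|F|}\,,\qquad\Psi(u,u')=\langle\hat u,\hat u'\rangle^2\,.$$
Both are positive semidefinite and have nonnegative entries. Their row sums are at most $1$ and $2|U|/m$ respectively. Also $\operatorname{tr}\Psi=|U|$, and \eqref{f:corr} says that $\operatorname{tr}P\Psi\ge\kappa|U|$. Put $j=\lfloor\log m/(5\log(1/\kappa))\rfloor$. Jensen's inequality gives $\operatorname{tr}P^{2j}\Psi\ge\kappa^{2j}|U|$, whence $\operatorname{tr}P^{2j}\ge\kappa^{2j}m/2\ge m^{1/2}$.

Thus some column $f$ of $P^j$ has $\|f\|_1\le1$ and $\|f\|_2^2\ge m^{1/2}/|U|$. By Jensen's inequality again,
$$\langle f,Pf\rangle\ge\|f\|_2^{2+1/j}\ge\gamma\|f\|_2^2\,,\qquad\text{where }\gamma=\kappa^{5C}\,.$$
For the sets $X_s=\{f>s\}$ we have $\int_0^\infty|X_s|\,2s\,ds=\|f\|_2^2$ and
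$$\int_0^\infty\langle1_{X_s},P1_{X_s}\rangle\,2s\,ds=\sum P(u,u')\min(f(u),f(u'))^2\ge\frac{\gamma^2}2\|f\|_2^2\,.$$
The last step is the Cauchy--Schwarz inequality, since the same sum with the maximum is at most $2\|f\|_2^2$. The range $s\le s_0=m^{1/4}/|U|$ contributes at most $2s_0\le\gamma^2\|f\|_2^2/4$. So for some $s>s_0$ the set $U'=X_s$ is nonempty and $\langle1_{U'},P1_{U'}\rangle\ge\gamma^2|U'|/4$. Clearly $|U'|\le m^{-1/4}|U|$.

With $F'=F\cap(Z\times U')$ this reads $\sum_F|F'|^2/|F|\ge\gamma^2|Z||U'|/4$. Hence the bunches $F'$ with $|F'|\ge\gamma^2|F|/8$ cover at least $\gamma^2|Z||U'|/8$ pairs, as required.
\end{proof}

\section{Differences modulo a subgroup of small rank}\label{sec:heights}

Let $A\subset k$ and $V\le k^*$. For distinct $x,y\in A$ put
$$F(x,y)=\{x'\in A\setminus\{y\}:\ (x'-y)/(x-y)\in V\}\,.$$
For fixed $y$ these sets partition $A\setminus\{y\}$. We call them the \emph{fibres} of $y$.

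\begin{theorem}\label{t:fibres}
Let $|A|=n$ and let $V$ have rank at most $n^{o(1)}$. Then there is $L=n^{o(1)}$ such that $|F(x,y)|\le L$ for all but $o(n^2)$ pairs $(x,y)$.
\end{theorem}

We begin with two independent lemmas. Write $[t,t';p,q]=\frac{(t-p)(t'-q)}{(t-q)(t'-p)}$ for the cross-ratio.

\begin{lemma}\label{l:height}
There is an absolute constant $C_0\ge2$ with the following property. Let $V$ have rank at most $r$, where $r\ge1$. Let $T\subset\Pb^1(k)$ consist of at least $C_0r$ points with $1+h(t)\le H$. If $p\ne q$ lie outside $T$ and $[t,t';p,q]\in V$ for all $t,t'\in T$, then $1+h(p)$ and $1+h(q)$ are at most $C_0rH$.
\end{lemma}

\begin{proof}
We may assume that $h(p)\ge\max(h(q),H)$. For distinct points $x,y$ let
$$\kappa_v(x,y)=-\log\frac{|x_0y_1-x_1y_0|_v}{\|x\|_v\|y\|_v}\ge0\,,$$
with the maximum norm at finite places and the Euclidean norm at infinite ones. By the product formula $0\le\|\kappa(x,y)\|-h(x)-h(y)\ll1$. The triangle inequality for the chordal metric gives
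$$\min(\kappa_v(x,z),\kappa_v(y,z))\le\kappa_v(x,y)+1_{v\mid\infty}\log2\,.$$
Fix $t_0\in T$. Applying \eqref{f:env} to $[t,t_0;p,q]$, we bound $|\kappa(t,p)-\kappa(t,q)|$ coordinatewise by $\kappa(t_0,p)+\kappa(t_0,q)+O(h(p))E$. Hence all the vectors $\kappa(t,p)$ are dominated by a single vector of norm $O(rh(p))$. For nonnegative numbers $\sum a_t\le\max a_t+\sum_{t\ne t'}\min(a_t,a_{t'})$. Therefore
$$|T|h(p)\le\sum_t\|\kappa(t,p)\|\ll rh(p)+|T|^2H\,.$$
It remains to apply this to a subset of $T$ whose size is a large constant multiple of $r$.
\end{proof}

For a function on $A\times A$, the symbol $\E$ denotes its average over all pairs.

\begin{lemma}\label{l:moment}
Let $T$ be a positive semidefinite kernel on $A\times A$ with $T(x,y)\le1$ for $x\ne y$ and $T(x,x)\le n^{o(1)}$. Let $\Theta$ be a symmetric kernel with $|\Theta|\le1$ such that $\E\,\Theta(x,y)f(x)f(y)\ge-o(1)$ whenever $|f|\le1$. Then $\E\,\Theta T\ge-o(1)$.
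\end{lemma}

\begin{proof}
Powers of kernels are taken pointwise, and eigenvalues refer to the uniform probability measure on $A$. If $f$ is a normalized eigenfunction of $\Theta$ with eigenvalue $\la$, then $|\la f|\le1$. So $\la^3\ge-o(1)$.

Fix $j\ge1$ and $\theta>0$. By Schur's product theorem $\E T^{2j+1}\ge0$. Hence $\E|T|^{2j+1}\le2+o(1)$, and so $\E T^2,\,\E T^{2j}\le3$. Write $T=T_1+T_2$, where $T_1$ is the spectral part with eigenvalues above $\theta$. The trace of $T_1$ is at most $3/\theta$, so $\E\,\Theta T_1\ge-o(1)$. It suffices to show that $\sigma=(\E T_2^2)^{1/2}$ is as small as we please for suitable $j$ and $\theta$.

Write $T_2(x,y)=\langle\phi(x),\phi(y)\rangle$, and put $\Sigma=\E\,\phi\otimes\phi$ and $\Phi=\E\,\phi^{\otimes2j}$. Then $\operatorname{tr}\Sigma^2=\sigma^2$ and the eigenvalues of $\Sigma$ are at most $\theta$. By Schur's theorem and Jensen's inequality,
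$$\|\Phi\|^2=\E T_2^{2j}\le\E T^{2j}\le3\,,\qquad\langle\Phi,\Sigma^{\otimes j}\rangle=\E\langle\phi,\Sigma\phi\rangle^j\ge\sigma^{2j}\,.$$
As $\Phi$ is symmetric, we may replace $\Sigma^{\otimes j}$ by its symmetrization. The squared norm of the latter is an average, over the $(2j-1)!!$ matchings of $2j$ indices, of products $\prod_i\operatorname{tr}\Sigma^{2l_i}$ with $\sum l_i=j$. One matching gives $\sigma^{2j}$, and each of the others gives at most $\theta^2\sigma^{2j-2}$. The Cauchy--Schwarz inequality now yields $\sigma^{2j+2}\le9/(2j-1)!!+3\theta^2$. Take $j$ large and then $\theta$ small.
\end{proof}

{\bf An extremal sequence.} Let $\cE(A,N)$ be the set of pairs with $|F(x,y)|\ge N$. Let $\alpha(s)$ be the largest limit of $|\cE(A,N)|/|A|^2$ along sequences $(k,A,V,N)$ with
$$N\to\infty\,,\qquad|A|\le N^{s+o(1)}\,,\qquad\operatorname{rank}V\le N^{o(1)}\,.$$
The maximum exists by a diagonal argument, and $\alpha(s)=0$ for $s<1$. Theorem \ref{t:fibres} follows if $\alpha(s)=0$ for all $s$. Suppose not, and let $s$ be the least multiple of $1/2$ with $\alpha=\alpha(s)>0$. Fix a sequence attaining $\alpha$, and put $n=|A|$, $r=1+\operatorname{rank}V$ and $\cE=\cE(A,N)$. Fibres of size at least $N$ will be called \emph{large}. In the rest of this section constants may depend on $\alpha$.

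Let $N'=N^{1-o(1)}$ and $w:A\to[0,1]$, and write $w(F)=\sum_{x\in F}w(x)$. Then
\begin{equation}\label{f:ext}
\sum_{x\ne y:\ w(F(x,y))\ge N'}w(x)w(y)\le(\alpha+o(1))\sum_{x\ne y}w(x)w(y)\,,
\end{equation}
and $\alpha$ may be replaced by $0$ if $w$ is supported on at most $nN^{-1/2}$ points. Indeed, every $B\subseteq A$ satisfies $|\cE(B,N'/2)|\le(\alpha+o(1))|B|(|B|-1)$, with $\alpha(s-1/2)=0$ in place of $\alpha$ if $|B|\le nN^{-1/2}$. Put each $x$ into $B$ independently with probability $w(x)$, take expectations, and use Chebyshev's inequality for $|B\cap F(x,y)|$.

Each $y$ has at most $n/N$ large fibres, so the choice $N'=N/\log N$ gives
\begin{equation}\label{f:ext0}
\sum_{(x,y)\in\cE}w(x)w(y)\le\alpha\,w(A)^2+o(n^2)\,.
\end{equation}

{\bf Bounding the heights.} For $g\in PGL_2(k)$ put $h_g(x)=1+h(gx)$, and consider the least number which bounds $h_g$ on at least half of $A$. Choose $g$ for which this number $H_0$ is within a factor two of its infimum. Let $Y_j=\{x\in A:h_g(x)\le(C_0r)^jH_0\}$. Take $J\to\infty$ with $(C_0r)^J=n^{o(1)}$, and choose $j<J$ with $|Y_{j+1}\setminus Y_j|\le n/J$.

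Apply Lemma \ref{l:height} to the images under $g$. If $y\notin Y_{j+1}$, then a fibre of $y$ has fewer than $C_0r$ points in $Y_j$ (take $p=y$, $q=\infty$). If $x\notin Y_{j+1}$ and $x'\ne x$, then $x'\in F(x,y)$ for fewer than $C_0r$ points $y\in Y_j$ (take $p=x$, $q=x'$). Thus only $O(rn^2/N+n^2/J)=o(n^2)$ pairs of $\cE$ have exactly one entry in $Y_j$.

Put $\vartheta=|Y_j|/n\ge1/2$. Applying \eqref{f:ext0} to $Y_j$ and to its complement, we get $\alpha\le\alpha(\vartheta^2+(1-\vartheta)^2)+o(1)$. So $\vartheta=1-o(1)$. In particular some fibre has $C_0r$ points in $Y_j$, and Lemma \ref{l:height} shows that $h_g(\infty)\le H:=(C_0r)^{j+1}H_0$.

We replace $A$ by $Y_j$ and $N$ by $N/2$. This loses $o(n^2)$ pairs of $\cE$, so the sequence remains extremal, and \eqref{f:ext} and \eqref{f:ext0} hold for it. A ratio $(z-y)/(x-y)$ is a cross-ratio of $gz,gx,gy,g\infty$. Hence
\begin{equation}\label{f:H}
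h\big((z-y)/(x-y)\big)\ll H\qquad\text{for all distinct }x,y,z\in A\,.
\end{equation}
Fix $\Lambda=n^{o(1)}$ with $\Lambda\to\infty$, $r\le\Lambda$ and $H\le\Lambda H_0$.

\medskip
{\bf Weights on subsets.} Below $S$ runs over the subsets of $A$ with $2\le|S|<n$. For a finite place $v$, let $\omega_v(S)$ be the length of the set of $t\in\R$ for which $S$ is cut out of $A$ by a closed $v$-adic ball of radius $e^t$. For an infinite place, embed $A$ in $\C$ accordingly. Give the closed discs with centre $c$ and radius $\rho$ the measure $dc\,d\rho/(\pi\rho^3)$, where $dc$ is area, and let $\omega_v(S)$ be the measure of the discs which cut out $S$. Put $\omega=\sum_vd_v\omega_v$.

The discs containing a given point $y$ have radius $e^t$ and centre $y+e^tb$. Here $t$ carries Lebesgue measure and $b$ is uniform in the unit disc. For fixed $b$ these discs are nested, and they contain $x$ exactly when $t\ge t_b(x)$, where
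\begin{equation}\label{f:tb}
\big|\,t_b(x)-\log|x-y|_v\big|\le-\log(1-|b|)\,.
\end{equation}
By rotation invariance, the mean over $b$ of $t_b(x)-\log|x-y|_v$ does not depend on $x$. The same description holds at finite places with $b=0$. Hence for $x,z\ne y$
\begin{equation}\label{f:log}
\log|z-y|_v-\log|x-y|_v=\sum_{S\ni y}\omega_v(S)\big(1_S(x)-1_S(z)\big)\,,
\end{equation}
and for distinct $x,y,z$
\begin{equation}\label{f:sep}
\sum_{S\ni x,y,\ S\not\ni z}\omega(S)\le2h\big((z-y)/(x-y)\big)+O(1)\ll H\,.
\end{equation}
In particular the weights are finite. By \eqref{f:log} and the product formula, $\sum_{S\ni x,y}\omega(S)$ has the same value $\omega_0$ for all pairs $x\ne y$.

Let $\mu$ be the uniform probability measure on $A$, and $\nu_F$ the one on $F\subseteq A$. Put
$$R_\tau(x,y)=\sum_{S\ni x,y,\ \mu(S)\le\tau}\omega(S)\quad(x\ne y)\,,\qquad R_\tau(x,x)=0\,,$$
and extend $R_\tau$ bilinearly to measures. Put also
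$$c_\tau(F,y)=\sum_{S\ni y,\ \mu(S)\notin(\tau,1-\tau)}\omega(S)\,\nu_F(S)(1-\nu_F(S))\,.$$

\begin{lemma}\label{l:weights}
Let $N^{-1/2}\le\tau\le1/2$. Then $R_\tau\ll H$ and
\begin{equation}\label{f:kernel}
\sum_{\mu(S)>\tau}\omega(S)1_S(x)1_S(y)=\omega_0-R_\tau(x,y)+O(H/\tau)1_{x=y}\,.
\end{equation}
For probability measures $\nu,\nu'$ on $A$ with atoms at most $\delta$,
\begin{equation}\label{f:var}
\sum_{\mu(S)>\tau}\omega(S)(\nu'(S)-\nu(S))^2\le2R_\tau(\nu',\nu)+O(\delta H/\tau)\,.
\end{equation}
For any family of disjoint nonempty sets $F$, each contained in a fibre of $y$,
\begin{equation}\label{f:cut}
\sum_F\mu(F)\,c_\tau(F,y)\ll r\tau H\,.
\end{equation}
\end{lemma}

\begin{proof}
Averaging \eqref{f:sep} over $z$ gives $R_\tau\ll H$. Averaging it over $y$ shows that the sets with $\mu(S)>\tau$ which contain $x$ but not $z$ have weight $O(H/\tau)$. This gives \eqref{f:kernel} on the diagonal, and off the diagonal it is the definition of $\omega_0$. Evaluating the quadratic form \eqref{f:kernel} at $\nu'-\nu$ gives \eqref{f:var}.

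For \eqref{f:cut}, fix $v$ and $b$. In the resulting chain of sets $S\ni y$, let $X$ be the union of those with $\mu(S)\le\tau$ and of the complements of those with $\mu(S)\ge1-\tau$. Then $\mu(X)\le2\tau$. If one of these sets separates $x,x'\in F$, then $x$ or $x'$ lies in $X$. Moreover $t$ lies between $t_b(x)$ and $t_b(x')$. By \eqref{f:env}, \eqref{f:H} and \eqref{f:tb} this interval has length at most $O(H)E_v-2\log(1-|b|)$. Average over $x$, $x'$ and $b$, and sum over $F$ and $v$.
\end{proof}

Thus small sets $S$ rarely split a fibre. Next we show that they carry much more weight than the right side of \eqref{f:cut}. Put $\beta=\alpha/10$, $\tau_1=\Lambda^{-8}$ and $\tau_2=\tau_1^{16}$.

\begin{lemma}\label{l:mass}
For large $n$ there is $\tau\in\{\tau_1,\tau_2\}$ such that $R_\tau(\nu_B,\nu_B)\ge\tau^{1/4}H$ for all $B\subseteq A$ with $|B|\ge(1-\beta)n$.
\end{lemma}

\begin{proof}
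Suppose not. Intersecting two exceptional sets, we find $B$ with $|B|\ge(1-2\beta)n$ such that $\nu=\nu_B$ satisfies $R_{\tau_i}(\nu,\nu)\ll\tau_i^{1/4}H$ for $i=1,2$. At least $\alpha n^2/2$ pairs $(x,y)\in B^2$ have $|F(x,y)\cap B|\ge\sqrt N$. By \eqref{f:cut} and Markov's inequality there are $\gg n$ points $y\in B$, which we call \emph{good}, having a fibre whose intersection $F$ with $B$ satisfies
\begin{equation}\label{f:good}
|F|\ge\sqrt N\,,\qquad c_{\tau_1}(F,y)\ll r\tau_1H\,,\qquad R_{\tau_2}(\nu_F,\nu)+R_{\tau_2}(\nu_F,y)\ll\tau_1^4H\,.
\end{equation}

Fix such $y$ and $F$, and let $\nu'\le2\nu_F$ be a probability measure. By \eqref{f:var},
\begin{equation}\label{f:var2}
\sum_{\mu(S)>\tau_2}\omega(S)(\nu'(S)-\nu(S))^2\ll\tau_1^4H\,.
\end{equation}
Let $\cB$ be the family of sets with $\tau_1<\mu(S)<1-\tau_1$. Its total weight is $O(H/\tau_1^2)$ by \eqref{f:sep}. So
\begin{equation}\label{f:equi}
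\sum_{S\in\cB}\omega(S)|\nu'(S)-\nu(S)|\ll\tau_1H\,.
\end{equation}
For the sets outside $\cB$ we use the bound $|\nu'(S)-\nu_F(S)|\le2\nu_F(S)(1-\nu_F(S))$. Then \eqref{f:log}, \eqref{f:good} and \eqref{f:equi} give
$$\big\|\E_{x\sim\nu'}\lv(x-y)-\E_{x\sim\nu_F}\lv(x-y)\big\|\ll r\tau_1H\,.$$
The vectors $\lv(x-y)$, $x\in F$, lie in a translate of the span of $\lv(V)$. Let $c_i(x)$ be their coordinates in the Auerbach basis. Take for $\nu'$ twice the half of $\nu_F$ on which $c_i$ is largest, splitting an atom if necessary. The $i$th coordinate of the vector above is then the mean deviation of $c_i$ from its median. Summing over $i$, we obtain
\begin{equation}\label{f:fluct}
\E_{x,x'\in F}\,h\big((x'-y)/(x-y)\big)\ll r^2\tau_1H\,.
\end{equation}

We first deduce that $H_0\ll1$. By \eqref{f:fluct}, the mean height of $(x_3-x_1)/(x_2-x_1)$ over distinct points of $F$ is $O(r^2\tau_1H+1)$. By \eqref{f:sep}, the same bound holds for $\sum_{S\in\cB}\omega(S)\nu_F(S)^2(1-\nu_F(S))$, since coinciding points contribute only $O(H\tau_1^{-2}/|F|)$. By \eqref{f:equi} it also holds with $\nu$ in place of $\nu_F$. Now let $x_1,\dots,x_4$ be random distinct points of $B$. Two applications of \eqref{f:log} give
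$$\E\,h([x_1,x_2;x_3,x_4])\ll\sum_S\omega(S)\,\Pb(x_1,x_3\in S,\ x_2,x_4\notin S)\,.$$
The sets in $\cB$ have just been estimated. Those with $\mu(S)\le\tau_1$ contribute $O(R_{\tau_1}(\nu,\nu))$, and those with $\mu(S)\ge1-\tau_1$ contribute $O(\tau_1H)$ by \eqref{f:sep}. The total is $O(H/\Lambda^2+1)$. Fixing three of the points suitably, we find $g'\in PGL_2(k)$ with $h_{g'}\ll H_0/\Lambda+1$ on at least $0.7n$ points of $A$. By the choice of $H_0$ this forces $H_0\ll1$.

Hence $H\ll\Lambda$, and $R_{\tau_2}(\nu_F,y)$ and the right sides of \eqref{f:var2} and \eqref{f:fluct} are all $o(1)$. The infinite places have total weight one. So there is an infinite place $v$ at which the local terms of these three quantities, with $\nu'=\nu_F$, are $o(1)$ for at least half of the good points. We keep only these points and work in the corresponding copy of $\C$.

For each good $y$ there is then $\rho_y$ such that $|x-y|=(1+o(1))\rho_y$ for all but $o(|F|)$ points $x\in F$. Fix a small $\delta>0$. Consider the discs containing $y$ with $|b|\le\delta/10$ and $t-\log\rho_y\in[\delta/3,2\delta/3]$. They have measure $\gg\delta^3$, each has $\nu_F$-mass $1-o(1)$, and each lies in $\{|x-y|\le e^\delta\rho_y\}$. Those of $\mu$-mass at most $\tau_2$ have measure $o(1)$. So by \eqref{f:var2} one of them has $\nu$-mass $1-o(1)$.

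Similarly, the discs with $|b|\le\delta/10$ and $t-\log\rho_y\in[-2\delta/3,-\delta/3]$ have $\nu_F$-mass $o(1)$ and contain $\{|x-y|\le e^{-\delta}\rho_y\}$. One of them has $\nu$-mass $o(1)$, either because its $\mu$-mass is at most $\tau_2$ or by \eqref{f:var2}. Letting $\delta\to0$, we see that $|x-y|=(1+o(1))\rho_y$ for all but $o(n)$ points $x\in B$. Hence there are four good points whose six mutual distances agree up to a factor $1+o(1)$. This is impossible in the plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fibres}]
Take $\tau$ from Lemma \ref{l:mass} and write $R=R_\tau$. Among the sets $B$ of size $\lceil(1-\beta)n\rceil$ choose one minimizing $R(\nu_B,\nu_B)$. Put $\nu=\nu_B$ and $a_0=\max_{y\in B}R(y,\nu)$. Then $\tau^{1/4}H\le a_0\ll H$. Exchanging one point shows that $R(x,\nu)\ge a_0$ for $x\notin B$.

By \eqref{f:kernel}, the positive semidefinite kernel
$$2a_0+\sum_{\mu(S)>\tau}\omega(S)(1_S(x)-\nu(S))(1_S(y)-\nu(S))$$
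equals $a(x)+a(y)-R(x,y)+O(H/\tau)1_{x=y}$, where
$$a(x)=R(x,\nu)+a_0-\tfrac12R(\nu,\nu)+O\big(H/(\tau n)\big)\asymp R(x,\nu)+a_0\,.$$
Let $T$ be its pointwise product with the positive semidefinite kernel
$$\frac1{a(x)+a(y)}=\int_0^\infty e^{-ta(x)}e^{-ta(y)}\,dt\,.$$
Then $T(x,x)\le n^{o(1)}$, and off the diagonal $T=1-W$, where $W(x,y)=R(x,y)/(a(x)+a(y))$. Since $\E T\ge0$ we have $\E W\le1+o(1)$. The pairs with $x\notin B$, $y\in B$ show that $\E W\gg1$.

Let $\Theta(x,y)=\alpha-\frac12(1_\cE(x,y)+1_\cE(y,x))$, so that $\E\Theta=o(1)$. Adding the inequalities \eqref{f:ext0} for $w=(1\pm f)/2$, we see that $\Theta$ satisfies the hypothesis of Lemma \ref{l:moment}. That lemma gives
\begin{equation}\label{f:lower}
\E\,1_\cE W\ge\alpha\,\E W-o(1)\gg1\,.
\end{equation}

Write $R=R'+R''$ with $R'=R_{N^{-1/2}}$, and correspondingly $W=W'+W''$. We claim that
\begin{equation}\label{f:upper}
\E\,1_\cE W'=o(1)\,,\qquad\E\,1_\cE W''\le\alpha\,\E W''+o(1)\,.
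\end{equation}
Apply \eqref{f:ext} with $N'=\tau N$ and $w=1_Se^{-ta}$, integrate over $t$, and sum with weights $\omega(S)$ over the relevant sets $S$. This proves \eqref{f:upper} apart from the contribution of large fibres $F$ with $w(F)<N'$. Since $a\gg a_0$, for a fixed large fibre $F$ of a point $y\in S$ this contribution is at most
$$\int_0^\infty w(F)1_{w(F)<N'}\,dt\ll\frac{\min(N',|F\cap S|)}{a_0}\ll\frac{|F|}{a_0}\Big(\tau\nu_F(S)+\nu_F(S)(1-\nu_F(S))\Big)\,.$$
Sum over $S$, $F$ and $y$, and divide by $n^2$. By Lemma \ref{l:weights} the result is $O(r\tau H/a_0)=o(1)$. This proves \eqref{f:upper}. Comparing it with \eqref{f:lower}, we get $\E W'=o(1)$.

Finally, let $F$ be a large fibre of $y$, and let $\nu'$ be the probability measure on $F$ proportional to $1/a$. Then $\nu'\ll\tau^{-1/4}\nu_F$. If $\mu(S)\le\tau$, then $\nu(S)\le1/4$, and so
$$\nu'(S)\le16(\nu'(S)-\nu(S))^2+2\nu'(S)(1-\nu'(S))\,.$$
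Using \eqref{f:var} with the threshold $N^{-1/2}$, we obtain
$$R''(\nu',y)\ll R'(\nu',\nu)+HN^{-1/2+o(1)}+\tau^{-1/2}c_\tau(F,y)\,.$$
Multiply by $\sum_{x\in F}1/a(x)$, which is $O(|F|/a_0)$, and sum over $F$ and $y$. By \eqref{f:cut},
$$\E\,1_\cE W''\ll\E_x\frac{R'(x,\nu)}{a(x)}+r\tau^{1/4}+o(1)\ll\E W'+o(1)=o(1)\,.$$
Here we used that $a(y)\ll a(x)$ for all $y\in B$ and $x\in A$. Thus $\E\,1_\cE W=o(1)$, which contradicts \eqref{f:lower}.
\end{proof}

\section{The proof of the main result}\label{sec:proof}

The final contradiction will come from the following lemma.

\begin{lemma}\label{l:char}
There is no sequence of finitely supported random variables $\la\in k^*$ with all of the following properties.

(i) $\HH(\la/\la')\le\HH(\la)+o(\log n)$ for an independent copy $\la'$, and $\HH(\la\G)=o(\log n)$ for some group $\G\le k^*$ of rank $o(\log n)$.

(ii) $\Pb(\la\in\cR)=o(1)$ for all sets $\cR$ with $|\cR|\le\sqrt n$.

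(iii) $\Pb(|\la|_v=1)\ge1/10$ at each finite place, $\Pb(|\log|\la|_v|<1)\ge1/10$ at each infinite place, and $\E\cos\arg\sigma(\la)\ge1/3$ for each embedding $\sigma:k\to\C$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $\G$. Choose at most $r$ finite places whose valuations, restricted to $\G$, span those of all finite places. Apply Theorem \ref{t:BSS} on the set of infinite places to the span of $\lv(\G)$ and the constant function. The weights add up to at most $9$. So we obtain at most $4(r+1)$ infinite places such that $\|\lv(g)\|\le3\max_v|\log|g|_v|$ for every unit $g\in\G$, the maximum being over these places.

Let $s=o(\log n)$ be the total number of chosen places. Let $\xi\in\Z^s$ record the valuation of $\la$ at the chosen finite places and $\lfloor\log|\la|_v\rfloor$ at the chosen infinite ones. Define $\xi'$ from $\la'$ in the same way. The quotient $\la/\la'$ determines $\xi-\xi'$ up to $2^s$ possibilities. Therefore
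$$\HH(\xi-\xi')-\HH(\xi)=\II(\xi;\xi-\xi')\le\II(\la;\la/\la')+s\log2=o(\log n)\,.$$
Let $e_i$ record whether $\xi_i$ is $-1$, $0$ or neither. Let the random variable $f_i$ be the entropy of $\xi_i$ conditioned on the observed values of $\xi_1,\dots,\xi_{i-1},e_i$, and define $f'_i$ likewise. By (iii), $f_i=0$ with probability at least $1/10$. The chain rule gives
$$\HH(\xi-\xi')\ge\sum_i\E\max(f_i,f_i')\ge\frac{11}{10}\sum_i\E f_i\ge\frac{11}{10}\big(\HH(\xi)-s\log3\big)\,.$$
Hence $\HH(\xi)=o(\log n)$.

Given $\la\G$ and $\xi$, the vector $\lv(\la)$ lies in a ball of radius $3$ in an affine space of dimension at most $r$. Split this ball into at most $(1+12/\eps)^r$ parts of diameter at most $\eps$, where $\eps\to0$ slowly. We obtain a function $J$ of $\la$ with $\HH(J)=o(\log n)$ such that $h(\la/\tilde\la)\le\eps$, where $\tilde\la$ is a conditionally independent copy of $\la$ given $J$.

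With probability $1-o(1)$ the variable $J$ takes one of its $\sqrt n$ most likely values. So (ii) gives $\E\max_t\Pb(\la=t\mid J)=o(1)$. Thus $\la/\tilde\la$ takes any given value with probability $o(1)$, and by Northcott's theorem its degree tends to infinity in probability. By Theorem \ref{t:Bilu}, the average over $\sigma$ of
$$\E\,e^{i\arg\sigma(\la/\tilde\la)}=\E\,\big|\E(e^{i\arg\sigma(\la)}\mid J)\big|^2$$
tends to zero. But each of these numbers is at least $1/9$ by (iii).
\end{proof}

In proving Theorems \ref{t:main} and \ref{t:AD} we may assume that $A$ lies in a number field $k$. Indeed, consider the $\Q$-algebra generated by $A$ and the inverses of the nonzero elements of $D-D$. It has a homomorphism to $\overline\Q$, which preserves $|A|$ and $|D|$ and does not increase $|DD|$ or $|D/D|$.

Consider a sequence of such sets with $n=|A|\to\infty$. Let $Z$ be $D_*$ or $D_*^{-1}$, and put $K=|ZD_*|/|Z|$. Let $M\le\log n$ tend to infinity, however slowly. Apply Theorem \ref{t:list} in $k^*$ with $m=\lceil n^{2/C}\rceil$, letting $C\to\infty$ and $\beta\to0$ slowly enough. We obtain a group $V$ of rank at most $n^{o(1)}$. For every multiset $U$ of at most $n^2$ elements of $D_*$ there are lists $\cL(w)$ of at most $M$ cosets such that
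\begin{equation}\label{f:list}
uV\in\cL(zu)\quad\text{for all but }o(|Z||U|)\text{ pairs }(z,u)\in Z\times U\,.
\end{equation}
There are at most $MK|Z|$ pairs consisting of an element $w\in ZD_*$ and a coset from $\cL(w)$. Hence
\begin{equation}\label{f:count}
|U|\ll MK\quad\text{if at least half of the pairs $(z,u)$ are determined by $(zu,uV)$}\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:AD}]
By Theorem \ref{t:fibres} the set $D_*$ meets at least $n^{1-o(1)}$ cosets of $V$. Let $U$ contain one element of $D_*$ from each of them. Then \eqref{f:count} gives $K\ge n^{1-o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If the theorem is false, then there is a sequence with $K=o(|D|^{1/2})$. Since $K\ge1$, we have $n\to\infty$. Choose $M$ so that
\begin{equation}\label{f:MK}
MK=o(|D|^{1/2})\,.
\end{equation}
By Theorem \ref{t:AD} we have $|D|=n^{2-o(1)}$.

\smallskip
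{\it Step 1: most differences lie in few translates of $\cS_\eta$.} Let $B\subseteq A$ be any set of size $n^{1-o(1)}$, and take $L$ from Theorem \ref{t:fibres} applied to $B$. Choose an integer $j=n^{o(1)}$ with $Ln/j=o(|B|)$, and put $\cS=\cS_{1/(2j)}$. In each coset of $V$ choose a maximal subset of $D_*$ which has at most $j$ elements and no ratio of distinct elements in $\cS$. Let $U$ be the union of these subsets.

For each $u\in U$, at most $|Z|/2$ elements $z$ satisfy $zu\in Zu'$ for another $u'\in U\cap uV$. So $|U|\le n$ by \eqref{f:count} and \eqref{f:MK}. At most $n/j$ cosets contain $j$ elements of $U$. They contain $x-y$ for at most $|B|Ln/j+o(|B|^2)=o(|B|^2)$ pairs $(x,y)\in B^2$. In the other cosets $D_*$ is covered by $U\cS$. Thus there is $B_0\subseteq B$ of size $(1-o(1))|B|$ such that each $x\in B_0$ satisfies $x-y\in U\cS$ for all but $o(|B|)$ points $y\in B$.

For $p\ne0$ put $\Delta_p=\{d\in D_*:d,\,d-p\in U\cS\}$. Apply Lemma \ref{l:paths}(b) to the product of any two of the groups given by Corollary \ref{c:sym}. We obtain
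\begin{equation}\label{f:Delta}
\begin{gathered}
|\Delta_p|\le n^{1+o(1)}\,,\text{ and for each }x\in B_0\cap(B_0+p)\\
\text{we have }x-y\in\Delta_p\text{ for all but }o(|B|)\text{ points }y\in B\,.
\end{gathered}
\end{equation}

{\it Step 2: a large subset with few repeated differences.} Form a graph on $A$ by choosing one edge $\{x,y\}$ with $x-y=\pm d$ for each pair $\{d,-d\}\subseteq D_*$. Let $B$ be the set of vertices of degree at least $|D_*|/(4n)$. It spans at least $|D_*|/4$ edges, so $|B|\gg|D|^{1/2}$. Also
\begin{equation}\label{f:SA}
|S-A|\ge|S|n^{1-o(1)}\qquad\text{for all }S\subseteq B\,.
\end{equation}
Take $B_0$ from Step 1. We claim that
\begin{equation}\label{f:Sidon}
|B_0\cap(B_0+p)|\le n^{o(1)}\qquad\text{for all }p\ne0\,.
\end{equation}

Suppose that $P=B_0\cap(B_0+p)$ has at least $n^\eps$ elements for some fixed $\eps>0$. By \eqref{f:Delta} and the Cauchy--Schwarz inequality, the additive energy satisfies
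$$\sum_{x,x'\in P}|B_0\cap(B_0+x-x')|=\En(P,B_0)\ge|P|^2n^{1-o(1)}\,.$$
The terms with $x=x'$ are negligible, so $|B_0\cap(B_0+p')|\ge n^{1-o(1)}$ for some $p'\ne0$. Repeating the argument with $p'$ gives $\En(B_0,B_0)\ge n^{3-o(1)}$. By the Balog--Szemer\'edi--Gowers Theorem and the Pl\"unnecke--Ruzsa inequality there is $S\subseteq B_0$ with $|S|\ge n^{1-o(1)}$ and $|S+S-S|\le n^{1+o(1)}$.

Let $T\subseteq A$ be maximal such that the sets $S-t$, $t\in T$, are disjoint. Then $S-A\subseteq S+S-S-T$, so $|T|\ge n^{1-o(1)}$ by \eqref{f:SA}. Shrink the larger of $S$ and $T$ to the size of the other, and apply Step 1 to $B'=S\cup T$. The set $S_0=S\cap B_0'$ has $n^{1-o(1)}$ elements and at most $n^{1+o(1)}$ differences. Hence $|S_0\cap(S_0+p)|\ge n^{1-o(1)}$ for some $p\ne0$. The differences $x-t$ with $x\in S_0\cap(S_0+p)$ and $t\in T$ are distinct, and there are $n^{2-o(1)}$ of them. By \eqref{f:Delta} for $B'$, almost all of them lie in a set of size $n^{1+o(1)}$. This contradiction proves \eqref{f:Sidon}.

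\smallskip
{\it Step 3: a random ratio.} Let $(x,y)$ be a uniform pair of distinct points of $B_0$, and let $z\in Z$ be uniform and independent of it. Put $q=x-y$ and $w=zq$. Let $(z',x')$ be a conditionally independent copy of $(z,x)$ given $(w,y,qV)$, and put
$$\la=\frac{x'-y}{x-y}=\frac z{z'}\,.$$
We shall show that $\la$ has all the properties in Lemma \ref{l:char}.

Let $x''$ be a conditionally independent copy of $x$ given $y$ alone. For every real positive definite function $\phi$ on $k^*$, Jensen's inequality gives
$$\E\,\phi(\la)\ge\E\,\phi\big((x''-y)/(x-y)\big)\,.$$
We apply this to $1_{|t|_v=1}$, to $\max(0,1-|\log|t|_v|)$ and to $\cos\arg\sigma(t)$. If $x''=x$, the value of $\phi$ on the right is $1$. Otherwise $(x,x'',y)$ is a uniform triple of distinct points, and we may average over the three vertices of the triangle. An ultrametric triangle has two equal sides. In a plane triangle, possibly degenerate, the two longest sides differ by a factor of at most $2$, and the cosines of the angles add up to at least $1$. Since $(1-\log2)/3>1/10$, this proves (iii).

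\smallskip
{\it Step 4: $\la$ takes many values.} Apply \eqref{f:list} to the multiset of all differences $x-y$. The values of $(w,y,qV)$ partition the triples $(z,x,y)$ into classes. Each class contributes $1/(|Z||B_0|(|B_0|-1))$ to the probability that $x'=x$. At most $MK|Z||B_0|$ classes have $qV\in\cL(w)$, and the others have total probability $o(1)$. By \eqref{f:MK},
\begin{equation}\label{f:one}
\Pb(\la=1)\ll MK/|B_0|+o(1)=o(1)\,.
\end{equation}
This is where the full strength of our assumption is used.

We write $\lesssim$, $\gtrsim$ and $\approx$ for relations valid up to an additive error $o(\log n)$. Theorem \ref{t:fibres} for $B_0$ gives $\E\log|F(x,y)|\approx0$. Since $x'\in F(x,y)$ and $z$ is independent of $(x,y)$, we get
\begin{equation}\label{f:indep}
\II(z;\la)\le\HH(x'\mid x,y)\approx0\,,\qquad\HH(qV)\ge\HH(qV\mid y)\gtrsim\log n\,.
\end{equation}
If a random variable $t$ always satisfies $zt\in Z$, then $\HH(z\mid t)\le\E\log|Z\cap tZ|$. By Markov's inequality,
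\begin{equation}\label{f:principle}
\text{if }zt\in Z\text{ and }\II(z;t)\approx0\,,\ \text{ then }\Pb(t\in\cS_\eta)=1-o(1)\text{ for some }\eta=n^{-o(1)}\,.
\end{equation}
In particular $\la\in\cS_\eta$ with probability $1-o(1)$ for such an $\eta$.

For $\cR\subseteq\cS_\eta\setminus\{1\}$, let $Q$ be the number of triples $(a,b,\rho)\in B_0^2\times\cR$ with $\rho a+(1-\rho)b\in B_0$. Two such triples with the same $(a,\rho)$ and with $b_1\ne b_2$ give elements $d=b_1-b_2$ and $d'=(1-\rho)d$ of $B_0-B_0$. By Lemma \ref{l:paths}(c) and Corollary \ref{c:sym} there are at most $n^{2+o(1)}$ such pairs $(d,d')$. By \eqref{f:Sidon} each of them determines $\rho,b_1,b_2$ and $a$ up to $n^{o(1)}$ choices. The Cauchy--Schwarz inequality now gives
$$Q^2\le n|\cR|\,(Q+n^{2+o(1)})\,.$$
So $Q=o(|B_0|^2)$ if $|\cR|\le n^{1-\eps}$ for a fixed $\eps>0$. Together with \eqref{f:one}, this shows that $\la$ lies in any given set of size $n^{1-\eps}$ with probability $o(1)$. This proves (ii), and also that $\HH(\la)\gtrsim\log n$.

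\smallskip
{\it Step 5: $\la$ has small doubling.} By \eqref{f:list} we have $\HH(qV\mid w)\approx0$. Also $\HH(w)\le\HH(z)+\log n$, since $K\le n$. Hence
$$\HH(z)\le\HH(w\mid qV)\approx\HH(w)-\HH(qV)\le\HH(z)+\log n-\HH(qV)\,.$$
In view of \eqref{f:indep}, this gives $\HH(qV)\approx\log n$ and $\HH(zq\mid qV)\approx\HH(z)$. By \eqref{f:Sidon} we have $\HH(q)\approx2\log n$, so $\HH(q\mid qV)\approx\log n$. For each value of $qV$, the conditional entropy of $zq$ is at least $\HH(z)$, and that of $q$ is at most $2\log n$. So by conditioning $q$ on a suitable coset we obtain a random variable $g$, which we take independent of everything else, with
$$\HH(g)\gtrsim\log n\,,\qquad\HH(zg)\approx\HH(z)\,.$$

Put $t=g/\la$. Then $\II(z;t)\approx0$ by \eqref{f:indep}, and $\HH(zt)=\HH(z'g)\approx\HH(z)$. Let $(\tilde z,\tilde t)$ be a conditionally independent copy of $(z,t)$ given $zt$. We have
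$$\HH(z,t,\tilde t)=2\HH(z,t)-\HH(zt)\approx\HH(z)+2\HH(t)\,.$$
Therefore $\II(z;t/\tilde t)\approx0$ and $\HH(t/\tilde t)\ge\HH(t\mid\tilde t)\approx\HH(t)$. The variable $t/\tilde t=\tilde z/z$ takes at most $n^4$ values, so \eqref{f:principle} and Corollary \ref{c:sym} give $\HH(t/\tilde t)\lesssim\log n$. Thus $\HH(g/\la)\lesssim\log n$. For an independent copy $\la'$ of $\la$, inequality \eqref{f:Ruzsa} yields
$$\HH(\la/\la')\le2\HH(g/\la)-\HH(g)\lesssim\log n\lesssim\HH(\la)\,.$$

It remains to find $\G$. By Corollary \ref{c:sym}, with probability $1-o(1)$ the variable $\la'$ lies in one of $n^{o(1)}$ groups $\G_1,\G_2,\ldots\le k^*$ of rank $o(\log n)$. Let $\iota$ be the first suitable index, and $\iota=0$ if there is none. Then $\HH(\iota)\approx0$. Given $\iota=i\ge1$, the quotient $\la/\la'$ determines $\la\G_i$. Hence
$$\HH(\la/\la')\ge\HH(\la'\mid\iota)+\sum_{i\ge1}\Pb(\iota=i)\,\HH(\la\G_i)\,,$$
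and so $\HH(\la\G_i)\approx0$ for some $i$. This proves (i). We have contradicted Lemma \ref{l:char}, and the theorem follows.
\end{proof}

The argument depends on heights and gives nothing for the prime field results of \cite{Sh}. In characteristic zero, a positive answer to the following question would remove the last factor $|A|^\eps$ from the conjecture of \cite{RNZ} on $D/D$.

\medskip
{\bf Question.} Is it true that $|D/D|\gg|A||D|$ for every finite $A\subset\C$ with $|A|\ge2$?

\end{document}
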